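\documentclass[a4paper,11pt,leqno]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\C{\mathbb C}
\def\cT{\mathcal T}\def\cM{\mathcal M}\def\eps{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\title{\textbf{A small Schr\"odinger map on $\T^2$ whose Sobolev norm tends to infinity}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every $2<s<3$ we construct a global Schr\"odinger map from $\T^2$ to $\mathbb S^2$ which starts arbitrarily close to a constant in $H^s$, keeps a uniformly small gradient, and has $H^s$ norm tending to infinity. Energy travels along long chains of resonant triads, driven by a one-dimensional finite-gap solution. Each transfer is realized by backward integration in a modulated moving frame.
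\end{abstract}

\section{Introduction}
\subsection{\textit{Setting of the problem and main result}}

Let $\T=\R/2\pi\Z$. The Schr\"odinger map equation, also called the undamped Landau--Lifshitz or Heisenberg equation, is
\begin{equation}\label{SM}
\partial_tu=u\times\Delta u,\qquad u(t,\cdot):\T^2\to\mathbb S^2 .
\end{equation}
It conserves the mean of $u$ and the energy $\int|\nabla u|^2$. Bourgain \cite{Bo} asked whether the higher Sobolev norms of a solution of a Hamiltonian dispersive equation on a compact domain can be unbounded in time. We answer this question for \eqref{SM}, with no forcing or potential added.

\begin{theorem}\label{main}
Let $2<s<3$, $\eps>0$ and $u_*\in\mathbb S^2$. There is a solution $u\in C([0,\infty);H^s(\T^2;\mathbb S^2))$ of \eqref{SM} such that
\[
\|u(0)-u_*\|_{H^s}\le\eps,\qquad \sup_{t\ge0}\|\nabla u(t)\|_{L^\infty}\le\eps,\qquad \lim_{t\to\infty}\|u(t)\|_{H^s}=\infty .
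\]
It is a limit of smooth global solutions in $C([0,T];H^s)$ for every $T$.
\end{theorem}

Global existence is part of the conclusion. We obtain no growth rate, and we do not treat $s\ge3$.

\subsection{\textit{Earlier works}}

Smooth data give local smooth solutions of \eqref{SM} \cite{SSB,DW}. On $\R^2$, solutions of small energy are global and have bounded Sobolev norms \cite{BIKT}. In one dimension, the Hasimoto transform reduces \eqref{SM} to the integrable focusing cubic NLS.

For the cubic NLS on $\T^2$, arbitrarily large finite growth was proved in \cite{CKSTT}. Unbounded orbits were then found for its resonant system \cite{Ha} and on $\R\times\T^2$ \cite{HPTV}. Recently Chen \cite{Ch} constructed solutions on $\T^2$ whose $H^s$ norm tends to infinity. For equations with derivatives in the nonlinearity, growth on finite time intervals is proved in \cite{MM,LMMT,CGIS}. We know of no earlier unbounded orbit for \eqref{SM} on a torus.

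The closest work is \cite{Ch}, from which we take the following scheme. A harmonic of a one-dimensional solution is tuned to create resonant triads. Each transfer converges to a new one-dimensional solution. The earlier transfers are then restored by a correction on a half-line. The transfer mechanism is different here: a chain replaces Chen's binary tree, and the couplings depend on the frequencies. The modulated frame and the estimates without loss of derivatives are specific to \eqref{SM}. Backward integration around a modulated profile was used to produce Sobolev growth for perturbed harmonic oscillators in \cite{FR,Cha}.

\subsection{\textit{Strategy of proof}}

Near a suitable one-dimensional solution (Section 3), waves of frequency $\lambda$ and amplitude $\lambda^{-s}$ interact in right triangles, at the rate $\nu=\lambda^{1-s}$. The background shifts their frequencies by $O(\lambda^{-2})$, which is negligible when $s<3$. For $s>2$, Section 4 builds an orbit of the triad system which starts small in $H^s$ and converges to a large one-dimensional state. Section 5 turns this orbit into an approximate solution. Section 6 corrects it to an exact solution and superposes the transfers already constructed. Section 7 iterates.

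\section{Preliminaries}
\subsection{\textit{Notations}}

Fix $2<s_0<s<3$. We write $\|\cdot\|_\rho$ for the $H^\rho$ norm, and $(x,y)$ for the points of $\T^2$. A function is \emph{$\lambda$-periodic} if it has period $2\pi/\lambda$ in $y$. In a suitably oriented stereographic coordinate $Z$ centred at $u_*$, equation \eqref{SM} reads
\begin{equation}\label{stereo}
iZ_t+\Delta Z=\frac{2\bar Z\,\nabla Z\cdot\nabla Z}{1+|Z|^2}.
\end{equation}
All our maps will have small gradient in $H^{s_0-1}$ and mean close to $u_*$, so that $\|Z\|_{s_0}\le1$.

\subsection{\textit{An energy estimate for differences}}

We use the Coulomb gauge. Put
\[
\mathsf a_\alpha=-\frac{2\Im(\bar Z\partial_\alpha Z)}{1+|Z|^2},\quad
\chi=\Delta^{-1}\partial_j\mathsf a_j,\quad A_\alpha=\mathsf a_\alpha-\partial_\alpha\chi,\quad
\psi=\frac{e^{i\chi}\nabla Z}{1+|Z|^2},
\]
where $\alpha=0$ refers to time and $j=1,2$.

\begin{lemma}\label{energy}
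Let $Z,\tilde Z,Z_v$ be smooth solutions in the unit ball of $H^{s_0}$, with $Z_v$ independent of $y$. Let $\rho=1$ or $\rho\ge s_0$. Set $d=Z-\tilde Z$, $e=\|\psi-\tilde\psi\|_{\rho-1}$ and
\[
\epsilon(t)=\|Z-Z_v\|_{s_0}+\|\tilde Z-Z_v\|_{s_0},\qquad
R(t)=\|d\|_{\rho-1}+\mathbf 1_{\rho>1}\|\tilde Z-Z_v\|_{\rho+1}\|d\|_{s_0}.
\]
Then $e+R$ is comparable to $\|d\|_\rho+R$, and
\[
|e(t_2)^2-e(t_1)^2|\lesssim R(t_1)^2+R(t_2)^2+\int_{t_1}^{t_2}(e+R)(\epsilon e+R)\,dt .
\]
The constants depend only on $\rho$ and on bounds for the derivatives of $Z_v$.
\end{lemma}

\begin{proof}
The first claim follows from the formula for $\psi$ and the product estimates. The gauged equations are (compare \cite{BIKT})
\begin{gather*}
\partial_t\psi_k=i(\nabla+iA)^2\psi_k-iA_0\psi_k-4\Im(\psi_k\bar\psi_j)\psi_j,\qquad
\operatorname{curl}\psi=i(A_2\psi_1-A_1\psi_2),\\
\operatorname{div}A=0,\quad \operatorname{curl}A=4\Im(\psi_1\bar\psi_2),\quad
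A_0=2|\psi|^2-4\Delta^{-1}\partial_j\partial_k\Re(\psi_j\bar\psi_k)+c(t).
\end{gather*}
The means of $A_\alpha$ are those of $\mathsf a_\alpha$. By \eqref{stereo} and integration by parts, they differ for $Z$ and $\tilde Z$ by $O(\|d\|_0+\epsilon\|d\|_1)$. For $Z_v$ we have $\psi=(\phi,0)$, and $A$ is constant in space.

Let $\delta=\psi-\tilde\psi$. Call a term negligible if its $H^{\rho-1}$ norm is $O(\epsilon e+R)$. Expand the difference of the two equations around $(\phi,0)$, keeping the transport term $A\cdot\nabla\delta$. Since $H^{s_0-1}$ is an algebra, the cubic terms which contain a further factor $\psi-(\phi,0)$ or $\tilde\psi-(\phi,0)$ are negligible. So is $(A-\tilde A)\cdot\nabla\tilde\psi$, because $A$ gains one derivative and $H^1\cdot H^{s_0-2}\subset L^2$. Commutators of $\phi$ with Riesz transforms are negligible. By the equation for $\operatorname{curl}\psi$, so is $\Delta^{-1}\partial_1\partial_j\delta_j-\delta_1$. Hence
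\[
\partial_t\delta=i\Delta\delta-2A\cdot\nabla\delta+iV\delta+2i\phi^2(\bar\delta_1,-\bar\delta_2)+\text{negligible},
\]
where $V$ is real, smooth and determined by $Z_v$.

Take the $H^{\rho-1}$ product with $\delta$. The field $A$ is real and divergence free, and $\|\nabla A\|_{s_0-1}\lesssim\epsilon$. The commutators with $A\cdot\nabla$ and $V$ are therefore negligible. The term with $\phi^2$ pairs $\overline{\hat\delta(n)}$ with $\overline{\hat\delta(n')}$. We integrate it by parts in time, dividing by $1+|n|^2+|n'|^2$, and use $\|\partial_t\delta-i\Delta\delta\|_{\rho-2}\lesssim e+R$. This gives boundary terms $O(R^2)$ and an integrand $O((e+R)R)$.
\end{proof}

In particular, taking $\tilde Z=Z_v=0$, a smooth solution can be continued as long as $\|Z\|_{s_0}\le1$.

\subsection{\textit{Dichotomies and shooting}}

An equation $r_t=L(t)r$ on a closed subspace of $L^2$, with propagator $S(t,t')$, has a \emph{dichotomy at rate $\mu>0$} if there are invariant projections $P(t)$ of finite rank and constants $K,\eta>0$ such that
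\begin{align*}
\|S(t,t')P(t')\|&\le Ke^{-(1+\eta)\mu(t-t')}&&(t\ge t'),\\
\|S(t,t')(1-P(t'))\|&\le Ke^{(1-\eta)\mu(t'-t)}&&(t\le t').
\end{align*}
By Duhamel's formula, a solution of $r_t=Lr+f$ on $[T',T]$ then satisfies
\begin{equation}\label{duhamel}
\sup e^{\mu t}\|r\|_0\lesssim e^{\mu T'}\|P(T')r(T')\|_0+e^{\mu T}\|r(T)\|_0+\mu^{-1}\sup e^{\mu t}\|f\|_0 .
\end{equation}
We use the standard \emph{roughness} of dichotomies \cite[\S7.6]{He}. Suppose that, on every interval of a sufficiently large fixed length, a propagator is sufficiently close to one having a dichotomy with given $K,\eta,\mu$. Then it has a dichotomy at rate $\mu$, with uniform constants. Moreover, among such propagators, $P(t)$ is continuous for locally uniform convergence.

\begin{lemma}[shooting]\label{shoot}
Let $L$ have a dichotomy at rate $\mu$ whose projections lie in a compact set. Consider an equation $r_t=Lr+f$ which is locally well posed for smooth data. Let $(B)$ be a bound $\|r(t)\|_*\le he^{-ct}$, where $0<c\le\mu$ and $\|\cdot\|_*$ is a Sobolev norm. Assume that under $(B)$ smooth solutions can be continued, and $\|f\|_0\le Ce^{-c't}(\|r\|_1+e^{-\mu t})$ with $c'>0$.

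Fix $T_0$ and $\xi_0\in\operatorname{Ran}P(T_0)$. Consider solutions on $[T',T]\subset[T_0,T]$ which satisfy $(B)$ and
\begin{equation}\label{bc}
P(T')r(T')=S(T',T_0)\xi_0,\qquad e^{\mu T}\|r(T)\|_\ell\le o(1)\big(1+\sup e^{\mu t}\|r\|_1\big)
\end{equation}
for each $\ell$, as $T\to\infty$. If for large $T$ all of them satisfy $(B)$ strictly, then there is one with $T'=T_0$.
\end{lemma}

\begin{proof}
By compactness there is a Fourier truncation $\Pi$ such that $P(T)\Pi$ is invertible on $\operatorname{Ran}P(T)$, uniformly in $T$. For $\xi\in\operatorname{Ran}P(T)$, solve backward from $r(T)=\Pi\xi$, and put
\[
\Gamma(T',\xi)=S(T,T')P(T')r(T')-S(T,T_0)\xi_0\in \operatorname{Ran}P(T).
\]
This map is continuous on the closure of the bounded, relatively open set of pairs $(T',\xi)$ for which $(B)$ holds strictly on $[T',T]$. At a zero of $\Gamma$, Duhamel's formula for $P(T)r(T)$ and the bound on $f$ give \eqref{bc}. So there is no zero on the boundary. The map $\Gamma(T,\cdot)$ is affine, and has degree $\pm1$ for large $T$. Hence $\Gamma(T_0,\cdot)$ has a zero.
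\end{proof}

\section{One-dimensional solutions}
\subsection{\textit{Moving frames}}

Write $Z=g\cdot w$, where $g(t,x)\in SU(2)$ acts by M\"obius transformations. The matrix $g^{-1}\partial_\alpha g$ generates a vector field $X_\alpha(w)$. With $Y_\alpha=\partial_\alpha w+X_\alpha(w)$, we have $\partial_\alpha Z=\partial_w(g\cdot w)\,Y_\alpha$, and \eqref{stereo} becomes
\[
iY_0+\partial_jY_j+X_j'(w)Y_j=2\bar w\,Y_jY_j/(1+|w|^2).
\]
Given $q(t,x)$ and $\kappa\in\R$, put $D=\partial_x+i\kappa$ and $M=\frac1{2\pi}\int|q|^2dx$. Take $X_2=0$ and
\[
X_1=q+i\kappa w+\bar qw^2,\qquad X_0=iDq+i(4M-\kappa^2-2|q|^2)w+\overline{iDq}\,w^2 .
\]
From now on we use the moving coordinate $x-2\kappa t$, which affects no norm. The compatibility condition for $g$ is
\begin{equation}\label{nls}
q_t=iq_{xx}+2i|q|^2q-4iMq,
\end{equation}
and the equation for $w$ is $w_t=L_qw+N_q(w)$, where
\begin{align}
L_qw&=i\Delta w+iV_qw-2iq^2\bar w,\qquad V_q=4(|q|^2-M),\notag\\
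N_q(w)&=4i\bar qwDw+2i\overline{Dq}\,w^2+2i\bar q^2w^3+2iq^2\bar w-2i\bar w\frac{(Dw+q+\bar qw^2)^2+w_y^2}{1+|w|^2}\label{N}\\
&=4i(\bar qw-q\bar w)Dw+2i\overline{Dq}\,w^2+\text{terms of degree}\ge3.\notag
\end{align}
Three facts will be used. The flow of $L_q$ preserves $\Im\int w_1\bar w_2$. The function $w=q$ solves $w_t=L_qw$. If $w$ is independent of $y$, then $w_t=L_qw$ says that $-iw$ solves the linearization of \eqref{nls} with $M$ frozen.

\subsection{\textit{Birkhoff coordinates}}

The equation for $\partial_xg$ is the Zakharov--Shabat problem, with spectral parameter $\kappa$. We recall the following facts. They are proved on a complex neighbourhood of zero, and so apply to the focusing equation \cite{GK,KLTZ}.

\begin{itemize}
\item[(F1)] There is an analytic symplectic diffeomorphism $\Phi:q\mapsto\sum z_ke^{ikx}$ near $0$ in $L^2(\T)$, with $d\Phi(0)=\mathrm{Id}$, which turns \eqref{nls} into $\dot z_k=-i\omega_k(I)z_k$. Here $I_k=|z_k|^2$ and $M=\sum I_k$. It commutes with translations and phase rotations \cite[\S2.1]{Ch}.
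\item[(F2)] Near $0$, the maps $\Phi^{\pm1}-\mathrm{Id}$ are analytic from $H^1$ to $H^2$ \cite{KST}, and $I\mapsto(\omega_k-k^2)_k$ is analytic from $\ell^1$ to $\ell^\infty$ \cite{Mo}.
\item[(F3)] The discriminant, that is the trace of the monodromy, depends only on $I$, and the actions are given by contour integrals of functions of it. If $z_k=0$, the corresponding periodic eigenvalue is double and real.
\end{itemize}
If $z_{-2}=0$, there is thus a real $\kappa(I)$ near $2$ at which the monodromy is $\pm\mathrm{Id}$. For this $\kappa$, the map $v=g\cdot0$ is a periodic solution of \eqref{SM}, determined by $q$ up to a rotation.

Let $\cT=\Phi^{-1}\{|z_k|^2=I_k\}$, where $I$ has finite support. If $\tau$ is tangent to $\cT$ at $q$, set
\begin{equation}\label{rec}
\zeta=i\tau,\qquad \alpha=4\partial_x^{-1}\Im(q\bar\zeta).\qquad\text{Then }D\zeta-i\alpha q\text{ is tangent to }\cT .
\end{equation}
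To see this, note that by (F3) the tangent space is spanned by the Hamiltonian vector fields of the discriminant at real parameters $\kappa'$. For such a field, $\zeta$ is a real multiple of the off-diagonal entry of the monodromy based at $x$. The differential equation of the monodromy gives $(\partial_x+i\kappa')\zeta=i(\alpha+\text{const})q$. Since $iq$ and $i\zeta$ are tangent, \eqref{rec} follows.

\subsection{\textit{A resonant harmonic}}

To first order, $\omega_k=k^2+2I_k$. For the plane wave with the single action $I_{-1}=I$, explicit computation gives
\[
\kappa=1+\sqrt{1-4I},\qquad \omega_0=2I-1+\sqrt{1-4I}=-2I^2+O(I^3).
\]
By the implicit function theorem, the equations $\kappa(I)=\kappa$ and $\omega_0(I)=0$ determine $(I_{-1},I_0)$ as Lipschitz functions of the other actions in $\ell^1$. Take $\kappa<2$ close to $2$, and the other actions much smaller than $(2-\kappa)^2$ in $\ell^1$. Then $I_0\sim I_{-1}^2>0$.

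We call such a torus \emph{admissible} if it is small in $H^1$, its support $J$ is finite, $-2\notin J$, and the numbers $1$ and $\omega_k$, $k\in J\setminus\{0\}$, are rationally independent. On $\{\omega_0=0\}$ each rational relation defines a null set, as its derivative at $I=0$ shows. By Fubini's theorem we can fix $\kappa$, arbitrarily close to $2$, so that for every $J$ almost every solution of the two equations has independent frequencies. We denote by $\cM(\cT)$ the compact set of all maps $v$ attached to points of $\cT$.

Expand an orbit on an admissible torus in harmonics $e^{i(kx-\Omega t)}$. By independence and the symmetries in (F1), the only harmonic with $\Omega\in\Z$ is $(k,\Omega)=(0,0)$. Its coefficient is
\begin{equation}\label{gamma}
\gamma=z_0+O(I_{-1}^{3/2})\neq0 .
\end{equation}

\section{The resonant system}

A \emph{triad} is a relation $n+n'=k$ with $n\perp n'$. A finite set $S\subset\R^2\setminus\{n_1=0\}$ is \emph{closed} if every triad of nonzero vectors with two members in $S$ lies in $S$. Each triad in $S$ contributes the following terms to the \emph{resonant system}:
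\begin{equation}\label{res}
\dot c_k\ni k_1c_nc_{n'},\qquad \dot c_n\ni-k_1c_k\bar c_{n'},\qquad \dot c_{n'}\ni-k_1c_k\bar c_n .
\end{equation}
Frequencies $(K,0)$ are called \emph{axial}, as are the states supported on them. Axial states are equilibria. Put $|c|_s^2=\sum|n|^{2s}|c_n|^2$.

\begin{proposition}\label{model}
For every $\delta>0$ there are a closed set $S\subset\Z^2$ and a solution $c(t)$, $t\ge0$, of \eqref{res} which converges exponentially to an axial state $c^\infty\ne0$ and satisfies $|c(0)|_s\le\delta|c^\infty|_s$. Moreover,
\begin{equation}\label{nonsq}
K'(K-K')\text{ is not a square, for distinct axial }(K,0),(K',0)\in S.
\end{equation}
\end{proposition}

By scaling, it suffices to find $S$ with rational coordinates.

\subsection{\textit{The frequencies}}

Identify $\R^2$ with $\C$. Given real parameters $t_1,\dots,t_N$, put
\[
n^0=1,\qquad n^j=\frac{n^{j-1}}{1+it_j},\qquad p^j=it_jn^j .
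\]
Then $n^j+p^j=n^{j-1}$ is a triad. Write $[A,B]=(\frac{A+B}2,\frac{A-B}2)$, and define $K_j^\pm$ by $p^j=[K_j^+,K_j^-]$. Let $K_\alpha$ run through these $2N$ numbers. The set $S$ consists of the \emph{chain} frequencies $n^j,\overline{n^j}$ and of the \emph{auxiliary} frequencies $[K_\alpha,0]$, $[0,K_\beta]$, $[K_\alpha,K_\beta]$.

\begin{lemma}\label{generic}
For parameters outside a proper algebraic set, $S$ is closed. Its only triads are $n^j+p^j=n^{j-1}$, their conjugates, and $[K_\alpha,0]+[0,K_\beta]=[K_\alpha,K_\beta]$.
\end{lemma}

\begin{proof}
We must show that no other relation $n\cdot k=0$ or $n\cdot k=|n|^2$, between differently labelled elements, holds identically. Test with $t_1>1$ close to $1$, and with $t_2\gg t_3\gg\cdots>0$ much smaller than $t_1-1$. Then $K_j^\pm\approx(t_j/t_1)K_1^\pm$ and $0<K_1^-\ll K_1^+$. So we may assume that the $K_\alpha$ are positive, that any two differ by a factor of at least $100$, and that $K_\alpha^2/(K_\beta K_{\beta'})\in[\frac1{10},10]$ only if $\alpha=\beta=\beta'$. In particular no first component vanishes identically.

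\emph{Two auxiliary frequencies.} Let $n=[A,B]$ and $k=[A',B']$, with $A\ge B\ge0$ by symmetry. Orthogonality forces $B=A'=0$. Suppose that $AA'+BB'=A^2+B^2$. Then $A'>A$ is impossible by size. If $A'<A$, then $BB'\approx A^2$, so $B=B'=A$, which gives the contradiction $A'=A$. Thus $A'=A$, and either $B=0$ or $k=n$.

\emph{Two chain frequencies.} They are not orthogonal when the parameters are small. The identity $\Re(n^i/n^j)=1$ holds only for $i\in\{j-1,j\}$. The identity $\Re(\overline{n^i}/n^j)=1$, with $i,j\ge1$, fails at $t_2=\dots=t_N=0$.

\emph{A chain frequency $n^j$ and an auxiliary frequency $k$.} The relation $n^j\cdot k=|n^j|^2$ fails for small parameters. For the other two relations, let $t_2,\dots,t_N\to0$. Then $n^0=[1,1]$, and $n^j\to[-K_1^-,K_1^+]/t_1$ for $j\ge1$.

If $k$ has a nonzero limit, orthogonality forces $k=p^1$. Since $K_1^\pm=\pm t_1+t_1^2+O(t_1^3)$, the relation $n^j\cdot k=|k|^2$ forces $j=0$ and $k\in\{p^1,\overline{p^1}\}$. If $k\to0$, both relations require $n^j\cdot k=o(|k|)$, which forces $j\ge1$ and $k=p^i$.

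Finally, $p^i\perp n^j$ holds identically only for $j=i$. The relation $n^j\cdot p^i=|p^i|^2$ means $(n^j-n^{i-1})\perp p^i$. It forces $j=i-1$, because all the $p^l$ point in nearly the same direction in the test configuration.
\end{proof}

We shall use parameters for which $|K_\alpha|<1$ and $K_j^+K_j^-<0$. The axial frequencies are $1$ and the $K_\alpha$. The number $K'(K-K')$ is negative if $K'=1$ or if $\{K,K'\}=\{K_j^+,K_j^-\}$. In the remaining cases $K'=K_j^\pm$, and this rational function has a simple zero along $t_j=0$, so it is not a square. By Hilbert's irreducibility theorem \cite{Se}, the rational parameters satisfying both Lemma \ref{generic} and \eqref{nonsq} are dense in this region.

We take real amplitudes, equal at conjugate frequencies. Let $a_j$, $\xi_\alpha$ and $Q_{\alpha\beta}$ be the amplitudes at $n^j$, $[K_\alpha,0]$ and $[K_\alpha,K_\beta]$. Let $y_j$ be the entry of $Q$ at $p^j$. With $g_j=\Re n^{j-1}$ and $g_{\alpha\beta}=(K_\alpha+K_\beta)/2$, the system reads
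\begin{equation}\label{real}
\begin{gathered}
\dot a_0=2g_1y_1a_1,\qquad \dot a_j=g_{j+1}y_{j+1}a_{j+1}-g_jy_ja_{j-1},\\
\dot\xi_\alpha=-\sum_\beta g_{\alpha\beta}Q_{\alpha\beta}\xi_\beta,\qquad \dot Q_{\alpha\beta}=g_{\alpha\beta}\xi_\alpha\xi_\beta,
\end{gathered}
\end{equation}
where $a_{N+1}=0$, and $\dot y_j$ has the additional term $-g_ja_{j-1}a_j$. We describe the orbit backward in time, from an axial state with $a_0=1$.

\subsection{\textit{Transport along the chain}}

Fix a small angle $\vartheta_0$ and a large integer $B$, and let the integer $R$ tend to infinity. Put $N=4BR$ and $\Lambda^2=R^{s/2}$. Since $s>2$, we have $R\ll\Lambda^2\ll R^{s-1}$.

Take $t_1$ very small and $|t_j|=R^{-1/2}$ for $j\ge2$. Choose the signs so that $\vartheta_j=|\arg n^j|$ first increases, and then stays in $[\vartheta_0/2,\vartheta_0]$. Thus $g_j\sim|n^j|\sim e^{-j/2R}$.

Suppose that at $t=0$ we have $\xi=0$, $a_j=\mathbf 1_{j=0}$ and $g_jy_j=\Lambda$ for all $j$. The quantities $a_0^2+2\sum_{j\ge1}a_j^2$ and $y_j^2-\sum_{i\ge j}a_i^2$ are conserved. Hence $g_jy_j=\Lambda(1+O(\Lambda^{-2}))$ for all time.

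The infinite chain with all couplings equal to $\Lambda$ is solved by the Bessel functions $J_j(2\tau)$, where $\tau=-\Lambda t$. For $0\le\tau\le BR$, the boundary value $J_{N+1}(2\tau)$ is exponentially small. The generator of the chain is skew-symmetric for the conserved norm, so $a-J(2\tau)=O(BR/\Lambda^2)$ in $\ell^2$. Since $J_j(2\tau)^2\lesssim1/\tau$ for $j\le\tau$, we obtain
\begin{equation}\label{gain}
\sum_j|n^j|^{2s}a_j^2\lesssim B^{-1}+o(1)\qquad\text{at }\tau=BR .
\end{equation}
Below, $y_j$ will be created, for $j\ge2$, from amplitudes $O(y_j/\vartheta_j)$ at frequencies $O(|p^j|)$. The total contribution of these modes to $|c|_s^2$ is
\begin{equation}\label{cost}
\lesssim\Lambda^2R^{-s}\sum_{j\ge2}|n^j|^{2s-2}\Big(\vartheta_0^{-2}+\frac R{(j-1)^2}\Big)\lesssim\Lambda^2R^{1-s}=o(1).
\end{equation}
We fix $B$, and then $R$, so that \eqref{gain} and \eqref{cost} are much smaller than $\delta^2$.

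\subsection{\textit{Switching on the chain}}

Consider the variables attached to one index $j$. Put $x_\pm=K_j^\pm\xi_\pm$, $G_\pm=K_j^\pm Q_{\pm\pm}$ and $g=\Re p^j$. When the other $\xi_\alpha$ vanish,
\begin{equation}\label{gate}
\dot G_\pm=x_\pm^2,\qquad \dot x_\pm=-G_\pm x_\pm-\frac{K_j^\pm}{K_j^\mp}\,gy_jx_\mp,\qquad
\dot y_j=\frac{g\,x_+x_-}{K_j^+K_j^-}-g_ja_{j-1}a_j .
\end{equation}
Without the term $gy_j$, the first two equations have the solutions $G=\rho\tanh\rho(t-t_\pm)$ and $x=\pm\rho\operatorname{sech}\rho(t-t_\pm)$, with independent choices of sign.

\emph{The indices $j\ge2$.} We keep $y_1=0$ and $a_i=0$ for $i\ge1$. In the variable $gy_j$, the coupling constant is $g^2/|K_j^+K_j^-|\sim\vartheta_j^2$. For small $\vartheta_0$, the solution with $t_\pm=0$ therefore persists on the stable manifold of the equilibrium $G_\pm=\rho$, $x_\pm=y_j=0$. It also converges as $t\to-\infty$, because there $G_\pm\approx-\rho$, so that both $x_\pm$ decay backward. Moreover $|y_j(-\infty)|\sim\vartheta_j\rho/|p^j|$. We choose $\rho=\rho_j$ and the signs so that $g_jy_j(-\infty)=\Lambda$. The amplitudes are $O(\rho_j/|p^j|)=O(y_j/\vartheta_j)$, as was used in \eqref{cost}.

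\emph{The index $j=1$.} We start from the equilibrium with $a_j=\mathbf 1_{j=0}$, $y_1=0$, $G_\pm=\rho_1$, and with the other $y_j$ already created. For large $\rho_1$, the directions $x_\pm$ span its strong stable space.

As $t_1\to0$, we have $g\to0$ and $g/(K_1^+K_1^-)\to-1$. In this limit the two pulses are exact, and they act on $y_1$ as the external force $-x_+x_-$. By shifting one pulse by a time $O(\rho_1^{-1}\log\rho_1)$, we give $x_+x_-$ the integral $\Lambda$. As $\rho_1\to\infty$, the force becomes an impulse, which raises $y_1$ from $0$ to $\Lambda$ in backward time and leaves $a$ unchanged.

We choose $\rho_1$ large, and then $t_1$ small. The strong stable manifold then contains an orbit which follows the transport of Section 4.2 as closely as we wish. The modes with index $1$ contribute $O(\rho_1^2t_1^{2s-2})$ to $|c|_s^2$, which is negligible. We now replace the $t_j$ by nearby rational parameters, as in Section 4.1.

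\emph{Concatenation.} We join these orbits in the order $j=N,\dots,2,1$. Suppose that we have an orbit $c(t)$ which performs the steps before $j$, and which converges exponentially to an axial state at $+\infty$ and to an equilibrium $\mathsf e$ at $-\infty$. We may add the constant axial amplitudes $G_\pm=\rho$ with index $j$. The variables belonging to later steps are kept at zero.

Along $c$, each of the two new variables $\xi$ has the closed variational system
\[
\dot\xi=-\rho\xi-\sum_\beta b_\beta(t)Q_\beta,\qquad \dot Q_\beta=b_\beta(t)\xi ,
\]
where the $b_\beta$ decay exponentially at both ends. Take the solution with $e^{\rho t}\xi\to1$ and $Q\to0$ at $+\infty$. Then $\varphi=e^{\rho t}\xi$ solves the Volterra equation
\[
\varphi(t)=1-\sum_\beta\int_t^\infty\!\!\int_{t'}^\infty b_\beta(t')b_\beta(t'')e^{-\rho(t''-t')}\varphi(t'')\,dt''dt' .
\]
So $\varphi(-\infty)$ is analytic in $\rho>0$, and tends to $1$ as $\rho\to\infty$. After an arbitrarily small change of $\rho_j$, it is nonzero for both new variables.

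For the reversed flow, $\mathsf e$ has a two-dimensional strong unstable manifold, tangent to the directions $x_\pm$. Indeed, the other exponents have real part at most $0$ if $j\ge2$, and at most $1$ if $j=1$. We have just shown that the stable manifold of the axial state contains a disc through a point of $c$ which is transverse to these slower directions. By the inclination lemma, the backward images of this disc accumulate on the whole strong unstable manifold of $\mathsf e$.

Hence there are orbits which converge exponentially to the axial state, and which follow $c$ and then step $j$ with any prescribed accuracy. For $j\ge2$, they again converge at $-\infty$ to a nearby equilibrium, since all the active $\xi_\alpha$ decay backward there. After the step $j=1$, \eqref{gain} and \eqref{cost} give a time at which $|c|_s\le\delta$, whereas $|c^\infty|_s\ge1$. A translation in time proves Proposition \ref{model}.\qed

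\section{Modulation}

Fix an admissible torus $\cT$ with support $J$, an orbit $q(t)$ on it, and the number $\gamma$ of \eqref{gamma}. Take $S$ from Proposition \ref{model}. From now on, $c(\tau)$ denotes a rescaling $\sigma c(\sigma\tau)$ of the orbit given there, divided by $-4\bar\gamma$. It solves $\dot c=\mathcal N_\gamma(c)$, in which a triad contributes $-4\bar\gamma k_1c_nc_{n'}$ to $\dot c_k$ and $4\gamma k_1c_k\bar c_{n'}$ to $\dot c_n$.

Let the integer $\lambda$ tend to infinity, and put
\[
a=\lambda^{-s},\qquad \nu=\lambda a,\qquad \mu=\mu_0\nu,\qquad\text{so that }\ \lambda^{-2}\ll\nu\ll\lambda^{-1}.
\]
Here $3\mu_0>0$ is smaller than the decay rate of $c-c^\infty$, and than all the nonzero numbers $4|\gamma Kc_K^\infty|$. Constants may depend on $\cT$, $S$ and $c$, but not on $\lambda$. We write $e_n=e^{i(n\cdot(x,y)-|n|^2t)}$ and $\|f\|_{\ell,\lambda}=\|(1+|n|/\lambda)^\ell\hat f\|_{\ell^2}$. For $\lambda$-periodic $f$,
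\begin{equation}\label{bern}
\|\hat f\|_{\ell^1}\lesssim\lambda^{1/2}\|f\|_{2,\lambda}.
\end{equation}

\subsection{\textit{The new torus}}

Add to $\Phi(q(0))$ the coordinates $z_{\lambda K}=i\nu Kc_K^\infty$. Adjust $I_{-1}$ and $I_0$ by $O(\nu^2)$, and the other actions by an arbitrarily small amount, to obtain an admissible torus $\cT'$. Let $q'(t)$ be the resulting orbit. Split $\Phi(q')=z^\flat+q^\sharp$ into the old and the new modes, and put $q^\flat=\Phi^{-1}(z^\flat)$. All space and time derivatives of $q^\flat$ are bounded. We claim that
\begin{equation}\label{split}
\|q'-q^\flat-q^\sharp\|_{\ell,\lambda}\lesssim\nu/\lambda\qquad\text{for every }\ell,
\end{equation}
everywhere on $\cT'$, and that the same bound holds for derivatives in the angles.

Indeed, by (F2) and symplectic transposition, $d\Phi^{-1}-\mathrm{Id}$ maps $H^1$ to $H^2$ and $H^{-2}$ to $H^{-1}$. It therefore maps $H^{-1}$ to $L^2$. Taylor's formula gives \eqref{split} for $\ell=0$, also for slightly complex angles. By (F1), a translation in $x$ with imaginary part at most $c/\lambda$ is such a change of the angles. Cauchy's estimates give the claim.

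\begin{lemma}\label{wkb}
Let $n\in\Z^2$ with $|n_1|\sim|n|\sim\lambda$. There are functions $G=O(\lambda^{-1})$ and $H=O(\lambda^{-2})$ of $(t,x)$, and $d_n(t)=O(\lambda^{-2})$, such that $E_n(b)=(1+G)be_n+H\overline{be_n}$ satisfies, for all $b\in\C$,
\[
(\partial_t-L_{q^\flat})E_n(b)=d_n\,be_n+O(\lambda^{-3})be_n+O(\lambda^{-3})\overline{be_n}.
\]
All the coefficients are finite combinations of uniformly smooth functions which do not depend on $n$.
\end{lemma}

\begin{proof}
We have $(\partial_t-i\Delta)(Ge_n)=(2n_1G_x+G_t-iG_{xx})e_n$. Thus a term $fe_n$, with $f$ of zero mean, can be removed with a gain of $\lambda^{-1}$. A term $f\bar e_n$ is removed by dividing by $2i|n|^2$.

The first corrector is $G_1=i\partial_x^{-1}V/2n_1$, where $V=V_{q^\flat}$. It leaves $\partial_tG_1-i\partial_x^2G_1-iVG_1$, which again has zero mean. So the first mean which cannot be removed has order $\lambda^{-2}$, and this is $d_n$. Three steps give the result.
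\end{proof}

It follows that, on $\cT'$,
\begin{equation}\label{freq}
\omega_{\lambda K}=\lambda^2K^2+O(\lambda^{-2}).
\end{equation}
Indeed, by (F2) we may compute this frequency at $z^\flat$, up to $O(\nu^2)$. Along the exact orbit of $z^\flat$, the equation $w_t=Lw$ has the solution $i\,d\Phi^{-1}e^{i(\lambda Kx-\omega t)}=ie^{i(\lambda Kx-\omega t)}+O(\lambda^{-1})$. Its symplectic products with $E_{(\lambda K,0)}(1)$ and $E_{(\lambda K,0)}(i)$ vary at rate $O(\lambda^{-2})$, which gives \eqref{freq}.

\subsection{\textit{The linearized flow}}

\begin{lemma}\label{dich}
For every orbit $q'$ on $\cT'$, consider $L_{q'}$ on $\lambda$-periodic functions with zero mean in $y$. It has a dichotomy at rate $\mu$, with constants independent of $\lambda$. Its propagator is uniformly bounded on time intervals of length $O(1/\nu)$.
\end{lemma}

\begin{proof}
We work on an interval of length $\ell/\nu$, with $\ell$ fixed. Errors are measured relative to the supremum of $\|w\|_0$. We have
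\begin{equation}\label{mass}
\frac d{dt}\|w\|_0^2=4\Im\int q'^2\bar w^2 .
\end{equation}
The sequence $\hat w(n)e^{i|n|^2t}$ has derivative $O(1)$ in $\ell^2$, and all its frequencies satisfy $|n|\ge\lambda$. After integration by parts in time, $(q^\flat)^2$ therefore contributes $O(\lambda^{-2}/\nu)=o(1)$ to the integral of \eqref{mass}. The rest of $q'^2$ is $O(\nu)$ in $L^\infty$. This proves the bound on the propagator.

For $|n_1|\sim|n|\sim\lambda$, define $b_n$ by $\Im(b_n\bar b)=\Im\langle w,E_n(b)\rangle$ for all $b\in\C$. By Lemma \ref{wkb} and \eqref{split}, we have $b_n=\hat w(n)e^{i|n|^2t}+o(1)$ in $\ell^2$. Up to $o(\nu)$ in $\ell^2$, $\dot b_n$ is the coefficient of $e_n$ in
\begin{equation}\label{coupl}
4i(\overline{q^\flat}q^\sharp+q^\flat\overline{q^\sharp})w-4iq^\flat q^\sharp\bar w .
\end{equation}
In particular $\dot b=O(\nu)$.

In \eqref{coupl}, and in the term $2q^\flat q^\sharp$ of \eqref{mass}, we may replace $q^\flat$ by finitely many harmonics of an orbit on $\cT$, with an arbitrarily small error. By \eqref{freq}, we may also give $q^\sharp$ its free time frequencies. Terms whose time frequency is $\gtrsim\lambda^2$ then integrate to $o(1)$, as above.

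In the other terms of \eqref{mass}, the two frequencies $n,n'$ of $w$ have size $O(\lambda)$ and satisfy $n_1n_1'\ge n_2^2/2$. So we can express these terms through the $b_n$, and they integrate to $o(1)$ unless their time frequency is exactly zero. This happens only for the harmonic \eqref{gamma}, and only for $n,n'\in\lambda\Sigma$, where
\[
\Sigma=\{n\in\Z^2:\ n_1(K-n_1)=n_2^2\ne0\ \text{for some $K$ with }c_K^\infty\ne0\}.
\]
The set $\Sigma$ is finite. Each $n\in\Sigma$ determines $K$, and hence its partner $n'=(K,0)-n$.

For $n\in\Sigma$, the first term of \eqref{coupl} produces the time frequencies $\pm2\lambda^2K'n_1$ and $\pm2\lambda^2K'(n_1-K')$, up to $O(\lambda)$. These are $\gtrsim\lambda^2$, by \eqref{nonsq}. So, up to $o(1)$, each pair solves
\[
\dot b_{\lambda n}=\nu h\,\bar b_{\lambda n'},\qquad \dot b_{\lambda n'}=\nu h\,\bar b_{\lambda n},\qquad |h|=4|\gamma Kc_K^\infty|.
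\]
These equations account for all the resonant terms of \eqref{mass}. Thus the norm of the remaining part of $w$ is conserved up to $o(1)$.

The propagator is therefore within $o(1)$ of a direct sum of an isometry and of blocks with exponents $\pm\nu|h|$. The phase of $h$ changes by $o(1)$ from one interval to the next. Since $\nu|h|>3\mu$, roughness gives the dichotomy.
\end{proof}

On functions independent of $y$, put $\eta=d\Phi(q')(-iw)$. Then $w_t=L_{q'}w$ becomes
\[
\dot\eta_k=-i\omega_k\eta_k+i\pi_k(w)z_k,\qquad \pi_k(w)=-d(\omega_k-4M)(\eta).
\]
The real functionals $\pi_k$ are conserved, and $|\pi_k(w)|\lesssim\|w\|_0$. We extend them to functions of $(x,y)$ by taking the mean in $y$. The growth is at most linear, so $L_{q'}$ has a dichotomy at rate $\mu$ on all $\lambda$-periodic functions, with constants depending on $\lambda$.

To obtain uniform constants, let $\theta_k$ be the angle of $z_k$, and put
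\[
\zeta_k=i\partial_{\theta_k}q',\qquad \tilde L=L_{q'}-\sum_{k\in J}\zeta_k\pi_k .
\]
This removes the secular terms with $k\in J$, and the others have $|z_k|\lesssim\nu$. So the propagator of $\tilde L$ on functions of $x$ is $O(1+\nu|t|)$. Consequently, \emph{Lemma \ref{dich} holds for $\tilde L$ on all $\lambda$-periodic functions.}

\subsection{\textit{The approximate solution}}

Let $q_\theta(t)$ be the orbit on $\cT'$ obtained by shifting the angles of $q'$ by $\theta$.

\begin{lemma}\label{approx}
For $|\theta|\le1/\lambda$ there is a $\lambda$-periodic function $W_\theta$ such that, for $t\ge0$ and every $\ell$,
\[
\|W_\theta\|_{\ell,\lambda}+\|\partial_\theta W_\theta\|_{\ell,\lambda}+\lambda^{-\ell}\|W_\theta\|_{C^\ell}\lesssim ae^{-2\mu t},\qquad
\|F_\theta\|_{\ell,\lambda}\lesssim a^2e^{-2\mu t},
\]
where $F_\theta=(\partial_t-L_{q_\theta})W_\theta-N_{q_\theta}(W_\theta)$. For bounded $\nu t$,
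\[
W_\theta=a\sum_{n\in S}(c_n(\nu t)-c_n^\infty)e_{\lambda n}+o(1)\qquad\text{in }H^s .
\]
\end{lemma}

\begin{proof}
Write $q^\sharp=\partial_x\big(a\sum c_n^\infty(t)e_{\lambda n}\big)$, and let $\gamma(t)$ be the mean of $q^\flat(t)$ in $x$. In the time $\tau=\nu t$, consider
\begin{equation}\label{pert}
\frac{db}{d\tau}=\mathcal N_{\gamma(t)}(c^\infty(t)+b)-\nu^{-1}(d_{\lambda n}b_n)_{n\in S}.
\end{equation}
The origin is an equilibrium. The last coefficient is $o(1)$, and by \eqref{freq} the phases of $c^\infty(t)$ move at speed $o(1)$. By unique ergodicity, the means of $\gamma(t)$ over $t$-intervals of length $\nu^{-1/2}$ tend to $\gamma$, uniformly.

Make the usual averaging change of variables, and rotate one member of each pair $n+n'=(K,0)$ with the phase of $c_K^\infty(t)$. The linear part of \eqref{pert} then converges, uniformly in $\tau$, to that of $\mathcal N_\gamma$ at $c^\infty$. The nonlinear part is bounded and converges locally uniformly. By continuity of stable manifolds, \eqref{pert} has a solution $b=O(e^{-2\mu_0\tau})$ which converges locally uniformly to $c-c^\infty$.

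Start with $W=a\sum_nE_{\lambda n}(b_n)$, where $E$ is built from $q^\flat_\theta$. We use Lemma \ref{wkb}, \eqref{split}, and the relations $\nu/\lambda=a$, $\nu^2\le a$ and $\lambda^{-3}\le a$. Up to admissible errors, the terms still to be balanced are \eqref{coupl} and $4i(\overline{q^\flat}W-q^\flat\bar W)W_x$. They have the form $\nu af(t,x)e_{\lambda n}e_{\lambda n'}$ or $\nu af(t,x)e_{\lambda k}\overline{e_{\lambda n}}$, with $f$ smooth and $O(e^{-2\mu t})$. There are three cases.

If $n\cdot n'\ne0$, or respectively $n\cdot(k-n)\ne0$, the term has a phase mismatch $\gtrsim\lambda^2$. Division by it gives a corrector whose error is $O(\nu a/\lambda)=O(a^2)$.

If the frequencies belong to a triad, the output frequency lies in $\lambda S$, because $S$ is closed. The mean of $f$ is cancelled by \eqref{pert}, up to $O(\nu a|\theta|)$. The rest of $f$ is removed as in Lemma \ref{wkb}, with a corrector and an error of size $a^2$.

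The terms with $k=n$ add up to $\sigma'(t)q^\flat$, where
\[
\sigma'=4\nu a\sum_nn_1\big(|c_n^\infty(t)+b_n|^2-|c_n^\infty(t)|^2\big)
\]
is real. Take $\sigma(\infty)=0$, and add to $W$ the corrector $\sigma q_\theta=O(ae^{-2\mu t})$. It removes these terms, since $q_\theta$ solves the linear equation. It does not change $\bar qW-q\bar W$, so it contributes only $O(a^2)$ to the nonlinearity.
\end{proof}

\subsection{\textit{Modulated equation}}

We now let the angles depend on time. Write $Z=g\cdot w$ with $w=W_\theta+r$. Take $X_1$ and $X_0$ as in Section 3.1, with $q=q_{\theta(t)}(t)$, and add to $X_0$ the field
\[
\sum_{k\in J}\pi_k(r)\,\big(\zeta_k^\theta+i\alpha_k^\theta w+\overline{\zeta_k^\theta}w^2\big).
\]
Here $\zeta_k^\theta=i\partial_{\theta_k}q_\theta$, and $\alpha_k^\theta$ is given by \eqref{rec}. The compatibility condition for $g$ becomes
\[
\dot\theta\cdot\partial_\theta q_\theta=\sum_{k\in J}\pi_k(r)(D\zeta_k^\theta-i\alpha_k^\theta q_\theta).
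\]
By \eqref{rec}, this is an ordinary differential equation for $\theta$. It gives
\begin{equation}\label{theta}
|\dot\theta|\lesssim\|r\|_0 .
\end{equation}
This is clear for the old angles. For the new ones, (F2) shows that $z\mapsto d\Phi(D\zeta_k-i\alpha_kq)$ is Lipschitz from $H^1$ to $H^1$. Its coordinate $\lambda K$ vanishes at $z^\flat$, so it is $O(\nu)=O(|z_{\lambda K}|)$ on $\cT'$.

Equation \eqref{SM} is now equivalent to
\begin{equation}\label{req}
\begin{split}
r_t={}&L_{q_\theta}r+N_{q_\theta}(W_\theta+r)-N_{q_\theta}(W_\theta)-F_\theta\\
&-\dot\theta\cdot\partial_\theta W_\theta-\sum_{k\in J}\pi_k(r)\big(\zeta_k^\theta+i\alpha_k^\theta w+\overline{\zeta_k^\theta}w^2\big).
\end{split}
\end{equation}
This system is locally well posed for smooth data: given a solution of \eqref{SM}, the pair $(\theta,g)$ solves a finite-dimensional equation.

\section{Backward Integration}

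Put $t_*=(\log\lambda)^2$. Let $v$ and $v'$ be the solutions attached to $q$ and $q'$, with frames which agree at $(t,x)=(0,0)$. By \eqref{split} and the equations for the frames, there is $c_0>0$ such that these frames are $O(\lambda^{-c_0})$-close in $H^{s_0}$ for $0\le t\le t_*$. Likewise, on any time interval of fixed length, every solution attached to $\cT'$ is $O(\lambda^{-c_0})$-close in $H^{s_0}$ to a solution attached to $\cT$.

\subsection{\textit{One transfer}}

\begin{proposition}\label{one}
For large $\lambda$ there is a smooth $\lambda$-periodic solution $U$ of \eqref{SM} on $[0,\infty)$ such that, for some $c_0>0$ and all $\ell$,
\[
\|U-v'\|_\ell\lesssim\lambda^\ell e^{-\mu t},\qquad \|U-v'\|_{s_0}\lesssim\lambda^{-c_0}e^{-\mu t},\qquad
\sup_{t\le t_*}\|U-v\|_s\le C|c(0)|_s+o(1).
\]
The constant $C$ depends only on $\cT$.
\end{proposition}

\begin{proof}
We solve \eqref{req} backward from a time $T$, with $\theta(T)=0$, under the bound
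\begin{equation}\label{boot}
\|r(t)\|_{6,\lambda}\le a\lambda^{-1}(\log\lambda)\,e^{-\mu t}.
\end{equation}
By \eqref{bern} and \eqref{theta}, this bound implies
\[
\lambda^{-j}\|w\|_{C^j}\lesssim ae^{-\mu t}\quad(j\le4),\qquad |\theta|\lesssim\lambda^{-2}(\log\lambda)e^{-\mu t}\le\nu e^{-\mu t}.
\]
Therefore $r_t=\tilde Lr+f$, with
\begin{equation}\label{fest}
\|f\|_0\lesssim\nu e^{-\mu t}\|r\|_{1,\lambda}+a^2e^{-2\mu t}.
\end{equation}

\emph{Recovering the derivative.} Let $\ell\ge2$ be even. Put $\mathcal H=-\Delta-V_{q_\theta}$ and
\[
r_\ell=\lambda^{-\ell}(1+|w|^2)^{-1}\mathcal H^{\ell/2}r .
\]
When we apply $\mathcal H^{\ell/2}$ to \eqref{req}, the only term which loses a derivative is $\mathsf B\cdot\nabla\mathcal H^{\ell/2}r$, where $\mathsf B=\partial N/\partial(\nabla w)$. A direct computation from \eqref{N} gives
\[
\Im\mathsf B=-2\nabla\log(1+|w|^2).
\]
The weight in $r_\ell$ cancels this imaginary part. It introduces coefficients of size $\lambda^2a^2e^{-2\mu t}$. The real part is integrated by parts. By the Moser estimates, all the nonlinear terms thus contribute $O(\nu e^{-\mu t}\|r\|_{\ell,\lambda}^2)$ to $\frac d{dt}\|r_\ell\|_0^2$.

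Next we treat the linear terms. By \eqref{split} and \eqref{bern}, the Fourier coefficients of $\partial_tV_{q_\theta}$ and $\partial_t(q_\theta^2)$ are $O(\nu\lambda^2)$ in $\ell^1$, with any weight $(1+|k|/\lambda)^j$. So $\lambda^{-\ell}[\partial_t,\mathcal H^{\ell/2}]r$ is $O(\nu\|r\|_{\ell-2,\lambda})$ in $L^2$. The terms $\pi_k(r)\zeta_k^\theta$ give $O(\nu\|r\|_0)$.

In the term $q_\theta^2\bar r$, we may replace $\mathcal H$ by $-\Delta$ and drop the weight, at a cost $O(\lambda^{-2}\|r\|^2_{\ell,\lambda})$. We then integrate by parts in time, as in Lemma \ref{energy}. This gives a boundary term $O(\lambda^{-2}\|r\|^2_{\ell,\lambda})$, and an integrand $O(\nu\|r\|^2_{\ell-1,\lambda})$ in addition to terms already counted.

Let $\mathcal E$ be $\|r_\ell\|_0^2$ corrected by this boundary term. Then $\|r\|_{\ell,\lambda}^2\lesssim\mathcal E+\|r\|_0^2$. Since $\lambda^{-2}\ll\mu$, interpolation gives
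\[
|\dot{\mathcal E}|\le(\mu+C\nu e^{-\mu t})|\mathcal E|+C\nu\|r\|_0^2+C\nu^{-1}a^4e^{-4\mu t}.
\]
By Gronwall's lemma,
\begin{equation}\label{high}
\|r(t)\|_{\ell,\lambda}^2\lesssim e^{\mu(T-t)}\|r(T)\|^2_{\ell,\lambda}+\|r(t)\|_0^2+\nu\!\int_t^T\!e^{\mu(t'-t)}\|r\|_0^2\,dt'+\frac{a^2}{\lambda^2}e^{-4\mu t}.
\end{equation}

\emph{Conclusion.} Take $T_0=\tau_0/\nu$, with $\tau_0$ large and fixed. We apply Lemma \ref{shoot} to $\tilde L$, with $\xi_0=0$. For $t\ge T_0$, the factor $e^{-\mu t}$ in \eqref{fest} is small. So \eqref{duhamel}, \eqref{bc}, \eqref{fest} and \eqref{high} give, for each $\ell$ and for large $T$,
\begin{equation}\label{rfinal}
\|r(t)\|_{\ell,\lambda}\lesssim a\lambda^{-1}e^{-\mu t}.
\end{equation}
This improves \eqref{boot}, and we obtain a solution on $[T_0,T]$. On $[0,T_0]$ the propagator of $\tilde L$ is bounded. There \eqref{fest}, \eqref{high} and Gronwall's lemma extend the solution, together with \eqref{rfinal}. Letting $T\to\infty$ along a subsequence gives a smooth solution on $[0,\infty)$.

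We have $|\theta|+\sum|\pi_k(r)|\lesssim\lambda^{-2}e^{-\mu t}$. Integrate the equations for the frames, and apply a constant rotation. The modulated frame is then within $O(\lambda^{-2}\nu^{-1}e^{-\mu t})$ of the frame of $v'$ in $H^{s_0}$, and within $O(\lambda^\ell e^{-\mu t})$ in $H^\ell$. This proves the first two estimates.

For $t\le t_*$, Lemma \ref{approx} and \eqref{split} give
\[
(Y_1,Y_2)=(q,0)+\nabla\Big(a\sum_nc_n(0)e_{\lambda n}\Big)+o(1)\qquad\text{in }H^{s-1}.
\]
The factor $\partial_w(g\cdot w)$ converges to that of $v$ in $H^{s_0}$, which embeds in the algebra $H^{s-1}$. The third estimate follows.
\end{proof}

\subsection{\textit{Restoring the earlier transfers}}

A \emph{tower} over $v$ consists of integers $\lambda_1\mid\lambda_2\mid\dots\mid\lambda_k$, rates $\mu_j>0$, and smooth solutions $u_1,\dots,u_k,u_{k+1}=v$ on $[0,\infty)$, uniformly close to $u_*$ in $H^{s_0}$. For $j\le k$ we require that:
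\begin{itemize}
\item $u_j$ is $\lambda_j$-periodic, and $\|u_j-u_{j+1}\|_\ell\le C_\ell e^{-\mu_jt}$ for all $\ell$;
\item for all orbits on $\cT$, $L_q$ has a dichotomy at rate $\mu_j$ on $\lambda_j$-periodic functions, with uniform constants.
\end{itemize}

\begin{proposition}\label{tower}
Let $|c(0)|_s\le1$, and let $\lambda$ be a large multiple of $\lambda_k$. A tower over $v$ gives a tower $u_1',\dots,u_k',U,v'$ over $v'$, with $\lambda_{k+1}=\lambda$ and $\mu_{k+1}=\mu$. As $\lambda\to\infty$, we have $u_j'\to u_j$ in $H^{s_0}$ locally uniformly in time, and
\begin{equation}\label{ind}
\|u_j'-U\|_{s_0}\le Ce^{-c_1t},\qquad \sup_{t\le t_*}\|u_j'-u_j\|_s\le C|c(0)|_s+o(1).
\end{equation}
The constants $C,c_1>0$ depend only on the old tower.
\end{proposition}

\begin{proof}
By roughness, the old dichotomies persist on $\cT'$, with uniform constants. Their projections $P'(t)$ along $q'$ converge to the projections $P(t)$ along $q$.

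Set $u'_{k+1}=U$, and argue by descending induction on $j$. We also carry along polynomial bounds in $\lambda$ for any fixed Sobolev norm of $u_j'$, uniformly in time. Let $r$ be the difference of the coordinates of $u_j'$ and $u_{j+1}'$ in the unmodulated frame of $v'$. Let $r^{\rm old}$ be the corresponding difference for the old tower. We apply Lemma \ref{shoot} to $L_{q'}$, at rate $\mu_j$, with
\[
\xi_0=P'(T_0)r^{\rm old}(T_0),\qquad (B):\ \|r\|_{s_0}\le e^{-c_2t},\qquad c_2=\frac{\mu_j}2\,\frac{s-s_0}{s-1}.
\]
The time $T_0$ will be large and independent of $\lambda$. Under $(B)$, on each unit interval beyond $T_0$, both solutions are as close as we wish in $H^{s_0}$ to a solution attached to $\cT$. So Lemma \ref{energy} applies with a small $\epsilon$ and uniform constants.

\emph{Step 1: decay.} By \eqref{N}, $r_t=L_{q'}r+f$, where $\|f\|_0/\|r\|_1$ is small and decays exponentially. Lemma \ref{energy} with $\rho=1$ bounds $\sup e^{\mu_jt}\|r\|_1$ by $C\sup e^{\mu_jt}\|r\|_0$, plus a terminal term. Together with \eqref{duhamel} and \eqref{bc}, this gives
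\begin{equation}\label{dec}
\|r\|_1\le Ce^{-\mu_jt},
\end{equation}
with $C$ independent of $T_0$ and $\lambda$. Lemma \ref{energy} with $\rho=\ell$, and interpolation in the term $R$, then give
\begin{equation}\label{poly}
\|r\|_\ell\le\lambda^{C_\ell}e^{-\mu_jt}.
\end{equation}
For $t\ge t_*$, this improves $(B)$.

\emph{Step 2: a uniform $H^s$ bound.} For $t\le t_*$, apply Lemma \ref{energy} with $\rho=s$ to $u_j'$, $u_j$ and $v$. The functions $\epsilon$ and $R\lesssim\|u_j'-u_j\|_{s_0}$ have bounded integrals on this interval, by $(B)$ and the induction hypothesis. At time $t_*$, \eqref{poly} and Proposition \ref{one} give
\[
\|u_j'-u_j\|_s\le C|c(0)|_s+o(1).
\]
Hence $\|u_j'-u_j\|_s\le C$ for $t\le t_*$, and so $\|u_j'-u_{j+1}'\|_s\le C$. Interpolation with \eqref{dec} yields $\|r\|_{s_0}\le Ce^{-2c_2t}$. This improves $(B)$ if $T_0$ is large.

Lemma \ref{shoot} and the limit $T\to\infty$ now give $u_j'$ on $[T_0,\infty)$. For fixed $\lambda$, Lemma \ref{energy} with $v'$ as the reference solution gives decay at rate $\mu_j$ in every Sobolev norm.

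\emph{Step 3: convergence.} Apply the argument of Step 1 to the difference of $u_j'$ and $u_j$, in the frame of $v$, on a fixed interval $[T_0,T_1]$. Use a rate $\mu'$ slightly smaller than $\mu_j$. By the choice of $\xi_0$, the component of this difference in $\operatorname{Ran}P(T_0)$ is $o(1)$. By \eqref{dec}, its $H^1$ norm at $T_1$ is $O(e^{-\mu_jT_1})+o(1)$. Therefore
\[
\limsup_{\lambda\to\infty}\ \sup_{[T_0,T_1]}e^{\mu't}\|u_j'-u_j\|_1\lesssim e^{-(\mu_j-\mu')T_1}.
\]
Letting $T_1\to\infty$ gives local uniform convergence in $H^1$, and then in $H^{s_0}$ by Step 2.

On $[0,T_0]$ we use Lemma \ref{energy} with $\rho=1$ and $\rho=s$, together with the bound $|\frac d{dt}\|d\|_0|\lesssim\|d\|_1$, which follows from \eqref{stereo}. A continuity argument extends $u_j'$, and its convergence to $u_j$, to this interval.

By dominated convergence, the quantities $\sup_{[0,t_*]}R$ and $\int_0^{t_*}R\,dt$ of Step 2 are now $o(1)$. Repeating that step on $[0,t_*]$ gives the second estimate in \eqref{ind}. Finally, the dichotomy required at level $k+1$ was proved in Section 5.2.
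\end{proof}

\section{Proof of Theorem \ref{main}}

We may assume that $\eps$ is small. Choose $\eps'>0$ so small that every map in
\[
\mathcal O_0=\{u:\ \|\nabla u\|_{s_0-1}<\eps'\}
\]
satisfies $\|\nabla u\|_{L^\infty}\le\eps$. Start with a small admissible torus $\cT_0$ with support $\{-1,0\}$, and an attached solution $u^{(0)}$. We choose them so that $\cM(\cT_0)\subset\mathcal O_0$ and $\|u^{(0)}(0)-u_*\|_s\le\eps/2$. This is a tower with $k=0$. Put $T_0=0$.

We construct towers over tori $\cT_k$, with first elements $u^{(k)}$. We also construct times $T_k$, and sets $\mathcal O_k=\{\|\Pi_k\nabla u\|_{s-1}>k\}$, where $\Pi_k$ is a Fourier truncation. They will satisfy
\begin{equation}\label{open}
\{u^{(k)}(t):t\ge T_i\}\cup\cM(\cT_k)\subset\mathcal O_i\qquad(0\le i\le k).
\end{equation}
The sets on the left are compact in $H^{s_0}$, and the $\mathcal O_i$ are open there.

Given the tower of rank $k$, use Proposition \ref{model} and scaling to make $|c^\infty|_s$ as large, and $|c(0)|_s$ as small, as we wish. Proposition \ref{tower} gives, for large $\lambda$, a tower of rank $k+1$ with
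\begin{equation}\label{cauchy}
\sup_{0\le t\le k}\|u^{(k+1)}(t)-u^{(k)}(t)\|_s\le2^{-k-2}\eps .
\end{equation}
On bounded time intervals, $u^{(k+1)}$ is close to $u^{(k)}$ in $H^{s_0}$. At late times it is close to $\cM(\cT_k)$, by \eqref{ind} and Proposition \ref{one}. The set $\cM(\cT_{k+1})$ is also close to $\cM(\cT_k)$. So \eqref{open} persists for $i\le k$ if $\lambda$ is large.

On $\cT_{k+1}$, \eqref{split} gives $\|q\|_{s-1}\ge\frac12|c^\infty|_s$. The frames are uniformly bounded in $H^{s_0}$. Hence $\|\nabla u\|_{s-1}>k+1$ on $\cM(\cT_{k+1})$, provided that $|c^\infty|_s$ was chosen large enough. By compactness, $\cM(\cT_{k+1})\subset\mathcal O_{k+1}$ for some truncation $\Pi_{k+1}$. Since $u^{(k+1)}(t)$ approaches $\cM(\cT_{k+1})$, we can choose $T_{k+1}$. This completes the induction.

By \eqref{cauchy}, $u^{(k)}$ converges in $C([0,T];H^s)$ for every $T$. The limit $u$ solves \eqref{SM}, and $\|u(0)-u_*\|_s\le\eps$. Passing to the limit in \eqref{open}, we obtain $\|\nabla u(t)\|_{L^\infty}\le\eps$ for all $t\ge0$, and $\|\nabla u(t)\|_{s-1}\ge i$ for all $t\ge T_i$. This proves Theorem \ref{main}.\qed

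\end{document}
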